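\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Fixed Spaces, Abelian Sections and Degrees of Central Elements in Finite $p$-Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite $p$-group and $V$ an $\mathbb F_pG$-module on which
every central element of order $p$ has minimal polynomial of degree at
least $d\geq3$. We prove that every subgroup $H$ of $G$ satisfies
\[
|V:C_V(H)|\geq|H:H'|^{(d-2)/22}.
\]
The exponent is best possible up to the absolute constant, and nothing
is assumed about the structure of $G$. It follows that a $p$-group with a
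faithful $kF$-module has a central element of order $p$ and degree at
most $15k+2$. For odd $p$, it also follows that every abelian section of
the quotient of a $p$-group $S$ by its Oliver subgroup $\mathfrak X(S)$
has order at most $|\Omega_1(Z(\mathfrak X(S)))|^{22/(p-2)}$. For $k=1$
the method is exact, and gives the Quadratic Conjecture and Oliver's
$p$-group conjecture.
\end{abstract}

\section{Introduction}

Since Thompson's replacement theorem \cite{Thompson}, it has been known
that an abelian $p$-subgroup which is large compared with the
codimension of its fixed space gives rise to elements with a quadratic
minimal polynomial. Oliver's $p$-group conjecture \cite{Oliver} asks, in
effect, whether an element with a short minimal polynomial can then be
found in the center of the ambient $p$-group.

All modules below are finite-dimensional right modules over
$\mathbb F_p$. We write $[v,g]=v(g-1)$, and $H'$ is the derived subgroup
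of $H$. The \emph{degree} of an element is the degree of its minimal
polynomial on the module. Elements of degree $2$ in a $p$-group are
\emph{quadratic}, and a subgroup $E$ is \emph{quadratic} if $[V,E,E]=0$.

Let $G\neq1$ be a finite $p$-group. Following Lynd \cite{Lynd}, we call
$V$ a \emph{PS-module of degree $d$} if every nonidentity element of
$\Omega_1(Z(G))$ has degree at least $d$. For $d\geq2$ such a module is
faithful, and necessarily $d\leq p$. For a real number $k>0$, a faithful
module $V$ is a \emph{$kF$-module} if
\[
|V:C_V(A)|\leq|A|^k
\]
for some elementary abelian subgroup $A\neq1$. When $k=1$, one calls $V$
an \emph{$F$-module} and $A$ an \emph{offender}. The cases $k=1$ and
$k=2$ are the ones that arise in local group theory; see \cite{GM} for
the latter.

Green, H\'ethelyi and Lilienthal \cite{GHL} showed that Oliver's
conjecture is equivalent to the statement that, for odd $p$, no PS-module
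of degree $p$ is an $F$-module. The \emph{Quadratic Conjecture} of Green,
H\'ethelyi and Mazza \cite[Conjecture~1.4]{GHM2} makes the same assertion
for degree $3$. It was verified for metabelian groups and groups of class
at most four in \cite{GHM1,GHM2}. Recently Duan and An obtained a class
bound that grows linearly with $p$.

\begin{prop}[{\cite[Corollary~1.4]{DA}}]\label{prop:DA}
If $p$ is odd and the finite $p$-group $G$ has class at most $p+2$, then
no PS-module of degree $3$ for $G$ is an $F$-module.
\end{prop}

Both conjectures are instances of a wider question: how large must
$|V:C_V(H)|$ be when all central elements have large degree? Our main
theorem answers it, up to a constant in the exponent, for abelian
subgroups and for the abelian quotients of arbitrary subgroups.

\begin{thm}\label{thm:main}
Let $V$ be a PS-module of degree $d\geq3$ for a finite $p$-group $G$.
Then
\[
|V:C_V(H)|\geq|H:H'|^{(d-2)/22}
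\]
for every subgroup $H\leq G$. If $H$ is abelian, then $22$ may be
replaced by $15$.
\end{thm}

No exponent larger than $d-2$ is possible, even for elementary abelian
groups (Remark~\ref{rem:sharp}). The main step in the proof also bounds
the full order of a subgroup. For $H\leq G$, define subspaces $C_i$ of
$V$ by
\[
C_0=C_V(H),\qquad C_{i+1}/C_i=C_{V/C_i}(H)\quad(i\geq0).
\]

\begin{thm}\label{thm:series}
Let $V$ be a PS-module of degree $d\geq3$ for a finite $p$-group $G$, and
let $1\neq H\leq G$. Then
\[
\prod_{i\geq0}|V:C_i|>|H|^{d-2}
\qquad\text{and}\qquad
\prod_{i\geq0}|V:C_i|\geq|H|^{(d-2)^2/12}.
\]
\end{thm}

If $H$ is quadratic, the product is just $|V:C_V(H)|$. The two theorems
have the following consequences.

\begin{cor}\label{cor:kF}
Let $V$ be a $kF$-module for a finite $p$-group $G$. Then
$\Omega_1(Z(G))$ contains a nonidentity element of degree at most
$15k+2$. If $k=1$, it contains a quadratic element.
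\end{cor}

\begin{cor}\label{cor:order}
Let $V$ be a PS-module of degree $d\geq3$ and dimension $n$ for a finite
$p$-group $G$ of derived length $\ell$. Then
\[
|G|\leq|V|^{22\ell/(d-2)}\leq|V|^{22\lceil\log_2n\rceil/(d-2)}.
\]
\end{cor}

The next corollary concerns the Oliver subgroups $\mathfrak X_d(S)$,
whose definition is recalled in Section~4. We write $\operatorname{rk}$
for the $p$-rank, and $J_e(S)$ for the subgroup generated by the
elementary abelian subgroups of largest rank.

\begin{cor}\label{cor:oliver}
Let $S$ be a finite $p$-group, let $3\leq d\leq p$, and put
$X=\mathfrak X_d(S)$.
\begin{enumerate}
\item Every abelian section of $S/X$ has order at most
$|\Omega_1(Z(X))|^{22/(d-2)}$.
\item If $B\leq S$ is elementary abelian and $|B:B\cap X|=p^r>1$, then
\[
\operatorname{rk}X-\operatorname{rk}B\geq
\max\Bigl\{1,\ \frac{d-17}{15}\,r\Bigr\}.
\]
\end{enumerate}
In particular, $J_e(S)\leq\mathfrak X_3(S)\leq\mathfrak X(S)$.
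\end{cor}

The case $k=1$ of Corollary~\ref{cor:kF} removes the class hypothesis
from Proposition~\ref{prop:DA}. The proof of that proposition goes
through the Weakly Closed Conjecture of \cite{GHM2}, which fails in
general \cite{GL}, so a different approach is needed. We use filtrations
of $V$ with real indices. A filtration gives heights to vectors and
weights to group elements, and we compare the total height with the total
weight.

Several ingredients are adapted from earlier work. The comparison is a
weighted form of the measuring argument of Chermak and Delgado \cite{CD}.
Finding an invariant optimum by strict convexity follows Kempf
\cite{Kempf}. Trading the stabilizer of a vector against its commutator
space is the idea behind the replacement theorems of Thompson and
Timmesfeld \cite{Thompson,Timmesfeld}. We do not determine the best
constants, and we do not know whether the factor $\ell$ in
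Corollary~\ref{cor:order} can be removed.

Section~2 develops the filtrations and proves Theorem~\ref{thm:series}.
Section~3 constructs short filtrations for subgroups of small class and
proves Theorem~\ref{thm:main}. The corollaries are deduced in Section~4.

\section{Proof of Theorem \ref{thm:series}}

Until Lemma~\ref{lem:top}, $G$ is any finite $p$-subgroup of
$\operatorname{GL}(V)$, where $V\neq0$.

\begin{defi}
A \emph{height function} is a map $h:V\to[0,\infty)\cup\{-\infty\}$ such
that $h(v)=-\infty$ exactly when $v=0$, and
$h(u+v)\leq\max\{h(u),h(v)\}$ for all $u,v\in V$.
\end{defi}

The sets $\{v:h(v)\leq a\}$ form a chain of subspaces. Hence $V$ has a
basis $e_1,\ldots,e_n$ that is \emph{adapted} to $h$, in the sense that
\[
h\Bigl(\sum\lambda_ie_i\Bigr)=\max\{h(e_i):\lambda_i\neq0\}.
\]
Conversely, any nonnegative values on a basis define a height function
by this formula. Any two chains of subspaces are spanned by subsets of
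one basis, so any two height functions have a common adapted basis.

For $a\geq0$, let $N_h(a)$ be the codimension of $\{v:h(v)\leq a\}$. It
is the number of $i$ with $h(e_i)>a$, so the multiset of the $h(e_i)$
depends only on $h$. Put
\[
R(h)=\max_ih(e_i),\qquad
\|h\|=\sum_ih(e_i)=\int_0^\infty N_h(a)\,da.
\]
If $f\leq h$ pointwise, then $N_f\leq N_h$.

The \emph{weight} of an endomorphism $Y\neq0$, with
$e_iY=\sum_jY_{ij}e_j$, is
\begin{equation}\label{eq:weight}
\min\{h(v)-h(vY):vY\neq0\}=\min\{h(e_i)-h(e_j):Y_{ij}\neq0\}.
\end{equation}
It is at most $R(h)$. The zero map has weight $\infty$. The weight of a
sum is at least the smaller of the two weights, and the weight of a
product is at least their sum. For $g\in G$, let $w_h(g)$ be the weight
of $g-1$, and put
\[
G_t=G_t(h)=\{g\in G:w_h(g)\geq t\}\qquad(t\geq0).
\]
These sets are subgroups, because
\begin{equation}\label{eq:product}
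xy-1=(x-1)+(y-1)+(x-1)(y-1).
\end{equation}
For $0<\theta\leq\infty$, define
\[
W_\theta(h)=\int_0^\theta\log_p|G_t|\,dt,\qquad W(h)=W_\infty(h).
\]

The group $G$ acts on height functions by $h^g(v)=h(vg^{-1})$. This
action preserves $N_h$ and $W_\theta(h)$. The stabilizer of $h$ is $G_0$,
and each $G_t$ is normal in $G_0$.

We regard height functions as points of $\mathbb R^{V\setminus\{0\}}$.
Those bounded above by a given one form a compact set. If $h$ changes by
at most $\varepsilon$, then the numbers $h(e_i)$, listed in increasing
order, change by at most $\varepsilon$, and the weights change by at most
$2\varepsilon$. Thus $R(h)$, $\|h\|$, $\sum_ih(e_i)^2$ and $W_\theta(h)$
are continuous in $h$.

The first lemma allows us to restrict attention to invariant height
functions.

\begin{lem}\label{lem:average}
For every height function $h$ there is a $G$-invariant height function
$f$ such that
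\begin{enumerate}
\item $\|f\|=\|h\|$ and $W(f)\geq W(h)$;
\item $f\leq b$ for every $G$-invariant height function $b$ with
$h\leq b$.
\end{enumerate}
In particular, $R(f)\leq R(h)$.
\end{lem}

\begin{proof}
Taking $b$ to be constant on $V\setminus\{0\}$, we see that (2) implies
$R(f)\leq R(h)$. The set $\mathcal F$ of all height functions satisfying
(1) and (2) is therefore compact. It contains $h$ and is stable under
$G$. Choose $f\in\mathcal F$ for which the sum of the squares of the
heights of an adapted basis is least.

Suppose that the stabilizer $P$ of $f$ is a proper subgroup of $G$. Pick
$g\in N_G(P)\setminus P$. Then $f'=f^g$ is a different member of
$\mathcal F$ with the same stabilizer $P$. On a common adapted basis,
define a height function $m$ by $m(e_i)=(f(e_i)+f'(e_i))/2$. Then
$\|m\|=\|h\|$ and $m\leq(f+f')/2$, so $m$ satisfies (2). Also
$\sum m(e_i)^2<\sum f(e_i)^2$. We shall have a contradiction once we show
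that $W(m)\geq W(f)$.

By \eqref{eq:weight},
\[
w_m(x)\geq\tfrac12\bigl(w_f(x)+w_{f'}(x)\bigr)\geq0\qquad(x\in P).
\]
Refine the chain of subgroups $G_t(f)$ to a chief series
$P=P_0>\cdots>P_r=1$, and put $D_i=P_{i-1}\setminus P_i$. Then $w_f$ is
constant on each $D_i$. A subgroup $Q\leq P$ meets exactly $\log_p|Q|$ of
the sets $D_i$. Hence, for $u\in\{f,f',m\}$,
\[
W(u)\geq\int_0^\infty\log_p|P\cap G_t(u)|\,dt
=\sum_{i=1}^r\max_{x\in D_i}w_u(x),
\]
with equality for $u=f$ and $u=f'$. Since $w_f$ is constant on $D_i$, we
obtain $W(m)\geq(W(f)+W(f'))/2=W(f)$.
\end{proof}

We next attach a Lie algebra to a height function $h$. Fix an adapted
basis, and let $V[s]$ be the span of its members of height $s$. This
makes $V$ a graded space, and every homogeneous basis is adapted to $h$.
Put $V[>a]=\bigoplus_{s>a}V[s]$. An endomorphism is \emph{homogeneous of
weight $t$} if it maps $V[s]$ into $V[s-t]$ for all $s$.

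For $t>0$ and $g\in G_t$, let $\pi_t(g)$ be the homogeneous component of
$g-1$ of weight $t$. By \eqref{eq:product}, $\pi_t$ is a homomorphism
from $G_t$ to the additive group of $\operatorname{End}(V)$. Denote its
image by $L_t$. The identity
\[
x^{-1}y^{-1}xy-1=(yx)^{-1}\bigl((x-1)(y-1)-(y-1)(x-1)\bigr)
\]
shows that the commutator of $x\in G_s$ and $y\in G_t$ lies in $G_{s+t}$,
and that $\pi_{s+t}$ maps it to the Lie bracket of $\pi_s(x)$ and
$\pi_t(y)$. Thus
\[
L=\bigoplus_{t>0}L_t
\]
is a graded Lie subalgebra of $\operatorname{End}(V)$, and its nilpotency
class is at most that of $G$.

In the next two lemmas, $0<\theta\leq\infty$ is fixed, and $M$ is the Lie
subalgebra generated by the $L_t$ with $t\leq\theta$.

\begin{lem}\label{lem:lower}
Let $U$ be a graded subspace of $V$. Put $U_0=U$ and
$U_{i+1}=U_i+U_iM$, and suppose that $U_{s-1}\subseteq V[>0]$ for some
integer $s\geq1$. Let
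\[
\gamma=\sum_{0<t\leq\theta}\gamma_t,\qquad
\gamma_t=\dim L_t/\{x\in L_t:Ux\subseteq U\}.
\]
Then, for all sufficiently small $\varepsilon>0$, there is a height
function $h'\leq h$ with
\[
W_\theta(h')\geq W_\theta(h)-\varepsilon\gamma,\qquad
\|h'\|\leq\|h\|-\varepsilon s\dim U.
\]
If $V[R(h)]\subseteq U$, then also $R(h')=R(h)-\varepsilon s$.
\end{lem}

\begin{proof}
Choose a homogeneous basis $e_1,\ldots,e_n$ containing a basis of each of
$U_0,\ldots,U_{s-1}$. Let $\delta_i$ be the number of indices $j$ with
$0\leq j<s$ and $e_i\in U_j$. Define
\[
h'(e_i)=h(e_i)-\varepsilon\delta_i.
\]
Since $U_{s-1}\subseteq V[>0]$, these values are nonnegative for small
$\varepsilon$. The assertions about $\|h'\|$ and $R(h')$ are clear.

Let $x\in M$. Since $U_jx\subseteq U_{j+1}$ for all $j$, a matrix entry
$x_{il}\neq0$ has $\delta_l\geq\delta_i-1$. Suppose in addition that
$Ux\subseteq U$. The identity
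\begin{equation}\label{eq:swap}
uyx=uxy+u(yx-xy)\qquad(u\in V,\ y\in M)
\end{equation}
shows by induction that $U_jx\subseteq U_j$ for all $j$. In this case
$x_{il}\neq0$ implies $\delta_l\geq\delta_i$.

Now take $g\in G$ with $w_h(g)=t$, where $0<t\leq\theta$ and $t$ is
finite. For small $\varepsilon$, the minimum in \eqref{eq:weight} that
defines $w_{h'}(g)$ is attained at a nonzero entry of $\pi_t(g)$. Hence
$w_{h'}(g)\geq t-\varepsilon$, and $w_{h'}(g)\geq t$ if $\pi_t(g)$
preserves $U$. Elements of weight greater than $\theta$ keep weight
greater than $\theta$.

We may take $\varepsilon$ smaller than the gaps between distinct weights.
It follows that $G_a(h')\geq G_a(h)$ for $0<a\leq\theta$, unless $a$ lies
in an interval $(t-\varepsilon,t]$ with $t\leq\theta$ and $L_t\neq0$. On
such an interval $G_a(h)=G_t(h)$, and $G_a(h')$ contains
\[
\{g\in G_t(h):U\pi_t(g)\subseteq U\},
\]
a subgroup of index $p^{\gamma_t}$ in $G_t(h)$. Integrating over $a$
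completes the proof.
\end{proof}

We now construct a subspace $U$ for which $\gamma$ is controlled by a
short interval of heights.

\begin{lem}\label{lem:cut}
Let $\tau>0$ be an upper bound for the weights occurring in $M$, and put
$\sigma=\min\{\theta,\tau\}$. Let $\tau\leq a<R(h)$. Then, for all
sufficiently small $\varepsilon>0$, there is a height function $h'\leq h$
with $R(h')=R(h)-\varepsilon$ and
\[
W_\theta(h')\geq W_\theta(h)-
\varepsilon\,\frac{N_h(a-\sigma)-N_h(a+\sigma)}{\lfloor a/\tau\rfloor}.
\]
\end{lem}

\begin{proof}
Let $v_1,\ldots,v_m$ be the members of the adapted basis with heights in
$(a,a+\sigma]$. Starting from $K^{(0)}=M$ and $T^{(0)}=0$, define graded
subspaces
\begin{align*}
K^{(i)}&=\{x\in K^{(i-1)}:v_ix\in T^{(i-1)}\},\\
T^{(i)}&=T^{(i-1)}+\langle v_i\rangle+v_iK^{(i-1)}.
\end{align*}
We claim that $K^{(i)}$ is a Lie subalgebra that preserves $T^{(i)}$.
Assume this for $i-1$. Then $K^{(i)}$ is the annihilator of a vector in
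the $K^{(i-1)}$-module $V/T^{(i-1)}$, so it is a subalgebra. For
$x\in K^{(i)}$ and $y\in K^{(i-1)}$, identity \eqref{eq:swap} gives
\[
v_iyx\in T^{(i-1)}+v_iK^{(i-1)}.
\]
The claim follows. Put $K=K^{(m)}$ and $T=T^{(m)}$.

The map $x\mapsto v_ix$ embeds $K^{(i-1)}/K^{(i)}$ in
$T^{(i)}/T^{(i-1)}$. It sends the components of weight at most $\sigma$
into components with heights in $(a-\sigma,a+\sigma]$. Summing over $i$,
we obtain
\begin{equation}\label{eq:cost}
\sum_{0<t\leq\sigma}\dim L_t/(K\cap L_t)\leq N_h(a-\sigma)-N_h(a+\sigma).
\end{equation}

Let
\[
U=T+V[>a]=T+V[>a+\sigma].
\]
For $t\leq\sigma$, the space $K\cap L_t$ preserves $T$ and maps
$V[>a+\sigma]$ into $V[>a]$, so it preserves $U$. Also $L_t=0$ for
$\sigma<t\leq\theta$. Hence the number $\gamma$ in Lemma~\ref{lem:lower}
is at most the right side of \eqref{eq:cost}.

We have $V[R(h)]\subseteq U\subseteq V[>a-\tau]$, and therefore
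$U_i\subseteq V[>a-(i+1)\tau]$. So Lemma~\ref{lem:lower} applies with
$s=\lfloor a/\tau\rfloor$. Using $\varepsilon/s$ in place of
$\varepsilon$ gives the result.
\end{proof}

The hypothesis on central elements enters only through the next lemma.

\begin{lem}\label{lem:top}
Let $V$ be a PS-module of degree $d\geq3$, and let $h$ be a $G$-invariant
height function. Then $L_t=0$ for $t>R(h)/(d-1)$.
\end{lem}

\begin{proof}
If $L_t\neq0$, then $G_t$ is a nontrivial normal subgroup of $G$. It
contains a central element $z$ of order $p$. The map $(z-1)^{d-1}$ is
nonzero and has weight at least $(d-1)t$. Hence $(d-1)t\leq R(h)$.
\end{proof}

\begin{thm}\label{thm:height}
Let $V$ be a PS-module of degree $d\geq3$ for $G$, and let $h$ be any
height function with $\|h\|>0$. Then
\[
\|h\|>(d-2)W(h)
\qquad\text{and}\qquad
\|h\|\geq\frac{(d-2)^2}{12}\,W(h).
\]
\end{thm}

\begin{proof}
Suppose that the first inequality fails. Maximize $(d-2)W(f)-\|f\|$ over
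the height functions $f$ with $R(f)\leq R(h)$. The value at $h$ is
nonnegative, and the value is $0$ when $\|f\|=0$. Thus there is a
maximizer with $\|f\|>0$. By Lemma~\ref{lem:average}, we may take it to
be $G$-invariant.

Form the grading and the Lie algebra $L$ for $f$, and put $R=R(f)$.
Choose $0\neq v\in V[R]$, and let $U=\langle v\rangle+vL$. We apply
Lemma~\ref{lem:lower} with $\theta=\infty$. By \eqref{eq:swap}, each
$x\in L$ with $vx=0$ preserves $U$, so
\[
\gamma\leq\dim vL=\dim U-1.
\]
By Lemma~\ref{lem:top}, the nonzero homogeneous vectors in $U_i$ have
height at least $R-(i+1)R/(d-1)$. We may therefore take $s=d-2$. The
lemma gives $f'\leq f$ with
\[
(d-2)W(f')-\|f'\|\geq(d-2)W(f)-\|f\|+\varepsilon(d-2),
\]
a contradiction. This proves the first inequality.

For the second, we may assume that $e=d-1\geq3$, since for $d=3$ it
follows from the first. By Lemma~\ref{lem:average}, we may also assume
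that $h$ is $G$-invariant. Put
\[
q=\lfloor e/2\rfloor,\qquad\lambda=q/e,\qquad
J=\sum_{j=q+1}^{e-1}j=\frac{(e-q-1)(e+q)}2.
\]
Fix $\eta>0$, and define the continuous increasing function
\[
\Lambda(R)=\int_0^R\Bigl(\frac{2N_h(\lambda u)}J+\eta\Bigr)\,du.
\]
Choose $f\leq h$ maximizing $W(f)-\Lambda(R(f))$. By
Lemma~\ref{lem:average}, we may take $f$ to be $G$-invariant.

Suppose that $R=R(f)>0$, and put $\tau=R/e$. For $q+1\leq j\leq e-1$, let
\[
n_j=N_f((j-1)\tau)-N_f((j+1)\tau).
\]
The intervals $((j-1)\tau,(j+1)\tau]$ lie in $(\lambda R,\infty)$ and
cover each point at most twice. Hence $\sum_jn_j\leq2N_h(\lambda R)$, and
some $j$ satisfies $n_j/j\leq2N_h(\lambda R)/J$. By Lemma~\ref{lem:top},
we can apply Lemma~\ref{lem:cut} with $\theta=\infty$ and $a=j\tau$. It
gives $f'\leq f$ with
\[
R(f')=R-\varepsilon,\qquad W(f')\geq W(f)-2\varepsilon N_h(\lambda R)/J.
\]
Since $N_h$ is nonincreasing,
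$\Lambda(R)-\Lambda(R-\varepsilon)>2\varepsilon N_h(\lambda R)/J$. This
contradicts the choice of $f$.

Thus $R(f)=0$, and the maximum is $0$. In particular,
\[
W(h)\leq\Lambda(R(h))\leq\frac{2\|h\|}{\lambda J}+\eta R(h).
\]
Letting $\eta$ tend to $0$, we obtain $\|h\|\geq(\lambda J/2)W(h)$.
Finally,
\[
\frac{\lambda J}2=
\begin{cases}
(e-1)^2(3e-1)/(32e)&\text{if $e$ is odd},\\
3e(e-2)/32&\text{if $e$ is even}.
\end{cases}
\]
For $e\geq3$, this is at least $(e-1)^2/12=(d-2)^2/12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
For $v\neq0$, let $h_H(v)$ be the least $i$ with $v\in C_i$. This defines
a height function, and $H\leq G_1(h_H)$. Hence
\[
W(h_H)\geq\log_p|H|,\qquad\|h_H\|=\sum_{i\geq0}\dim V/C_i>0.
\]
Now apply Theorem~\ref{thm:height}.
\end{proof}

\section{Subgroups of small nilpotency class}

The series $(C_i)$ may be very long, even when $H$ is abelian, so
Theorem~\ref{thm:main} does not follow directly from
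Theorem~\ref{thm:series}. We use Lemma~\ref{lem:cut} a second time to
shorten $h_H$.

\begin{lem}\label{lem:short}
Let $H\leq\operatorname{GL}(V)$ have order $p^r>1$ and class at most $c$.
Put $N=\dim V/C_V(H)$ and $k=N/r$. Then there is a height function $f$
such that
\[
\int_0^1\log_p|H_t(f)|\,dt\geq\frac r2,\qquad\|f\|\leq c(1+8k)N.
\]
\end{lem}

\begin{proof}
We use the notation of Section~2 with $H$ in place of $G$ and with
$\theta=1$, so that the integral is $W_1(f)$. For any height function,
the Lie algebra $M$ has class at most $c$ and is generated in weights at
most $1$. All its weights are therefore at most $c$, and
Lemma~\ref{lem:cut} applies with $\tau=c$ and $\sigma=1$.

Put $R_0=c(1+8k)$ and
\[
\Lambda(R)=\int_{R_0}^{\max\{R,R_0\}}\frac{4cN}{(u-c)^2}\,du.
\]
Then $0\leq\Lambda(R)\leq4cN/(R_0-c)=r/2$. Choose $f\leq h_H$ maximizing
$W_1(f)-\Lambda(R(f))$. Since $W_1(h_H)=r$, the maximum is at least
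$r/2$, and so $W_1(f)\geq r/2$. Also $N_f(0)\leq N$, and hence
$\|f\|\leq NR(f)$. It remains to show that $R=R(f)$ is at most $R_0$.

Suppose that $R>R_0$. A positive height belongs to $(a-1,a+1]$ for a set
of values $a$ of measure $2$. The height $0$ belongs to no such interval
with $a\geq c$. Therefore
\[
\int_c^R\bigl(N_f(a-1)-N_f(a+1)\bigr)\,da\leq2N.
\]
The function $x\mapsto\int_0^x\lfloor u\rfloor\,du$ is the piecewise
linear interpolation of the convex function $x(x-1)/2$ at the integers.
Therefore
\[
\int_c^R\lfloor a/c\rfloor\,da\geq\frac{R(R-c)}{2c}.
\]
It follows that some $a\in[c,R)$ satisfies
\[
\frac{N_f(a-1)-N_f(a+1)}{\lfloor a/c\rfloor}
\leq\frac{4cN}{R(R-c)}<\frac{4cN}{(R-c)^2}.
\]
For small $\varepsilon$, Lemma~\ref{lem:cut} now gives $f'\leq f$ with
$R(f')=R-\varepsilon$ and
\[
W_1(f)-W_1(f')<\frac{4cN\varepsilon}{(R-c)^2}
\leq\Lambda(R)-\Lambda(R-\varepsilon).
\]
This contradicts the choice of $f$.
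\end{proof}

\begin{thm}\label{thm:class}
Let $V$ be a PS-module of degree $d\geq3$ for $G$. Let $1\neq H\leq G$
have class at most $c$, and write $|V:C_V(H)|=|H|^k$. Then
\[
\max\Bigl\{d-2,\ \frac{(d-2)^2}{12}\Bigr\}\leq2ck(1+8k).
\]
\end{thm}

\begin{proof}
Let $f$ be given by Lemma~\ref{lem:short}. Since $H_t(f)\leq G_t(f)$, the
total weight for $G$ satisfies $W(f)\geq r/2$. In particular $\|f\|>0$,
and $\|f\|/W(f)\leq2ck(1+8k)$. Apply Theorem~\ref{thm:height}.
\end{proof}

A theorem of Thompson reduces the general case to class two.

\begin{thm}[Thompson \cite{Thompson}; see also
{\cite[Theorem~2.1]{ES}}]\label{thm:thompson}
Let $P$ be a finite $p$-group such that $|Q:Q'|<|P:P'|$ for every proper
subgroup $Q$ of $P$. Then $P$ has class at most $2$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $H\neq1$. Choose $P\leq H$ minimal subject to
$|P:P'|\geq|H:H'|$. By Theorem~\ref{thm:thompson}, $P$ has class at most
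$2$. Write $|V:C_V(P)|=|P|^k$, and put
\[
x=d-2,\qquad\kappa=\max\{x,x^2/12\}.
\]
If $k<x/22$, then Theorem~\ref{thm:class} gives
\[
\kappa\leq4k+32k^2<\frac{2x}{11}+\frac{8x^2}{121}
\leq\Bigl(\frac{22}{121}+\frac{96}{121}\Bigr)\kappa<\kappa,
\]
which is impossible. Hence
\[
|V:C_V(H)|\geq|V:C_V(P)|\geq|P|^{x/22}\geq|H:H'|^{x/22}.
\]
If $H$ is abelian, then $P=H$ and we may take $c=1$. In this case
$k<x/15$ would give
\[
\kappa\leq2k+16k^2<\frac{2x}{15}+\frac{16x^2}{225}
\leq\frac{222}{225}\,\kappa,
\]
which is again impossible.
\end{proof}

\begin{rem}\label{rem:sharp}
Theorems~\ref{thm:main} and~\ref{thm:series} have the correct order of
growth in $d$. Let $3\leq d\leq p$, let $q$ be a power of $p$, and let
$V$ be the additive group of those elements of $\mathbb F_q[t]/(t^d)$
whose constant term lies in $\mathbb F_p$. Let
$a\in H=G=(\mathbb F_q,+)$ act as multiplication by
$\sum_{i<d}(at)^i/i!$. Every nonidentity element has degree $d$, and
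$C_i=(t^{d-1-i})$ for $0\leq i\leq d-2$. Thus
\[
|V:C_V(H)|=p\,|H|^{d-2},\qquad
\prod_{i\geq0}|V:C_i|=p^{d-1}|H|^{(d-1)(d-2)/2}.
\]
Since $q$ can be arbitrarily large, the exponents in the two theorems
cannot exceed $d-2$ and $(d-1)(d-2)/2$, respectively.
\end{rem}

\section{Offenders and Oliver subgroups}

We first recall the two facts from the literature that are needed for
the corollaries. The first is a consequence of Timmesfeld's replacement
theorem.

\begin{lem}[{\cite[Proposition~4.5]{GHM2}}]\label{lem:offender}
Every $F$-module for a finite $p$-group has a quadratic offender.
\end{lem}

\begin{defi}[{\cite[Definition~2.1]{Lynd}}]
Let $S$ be a finite $p$-group and $3\leq d\leq p$. Consider the chains
$1=Q_0\leq Q_1\leq\cdots\leq Q_m$ of normal subgroups of $S$ in which
\[
[\Omega_1(C_S(Q_{i-1})),\underbrace{Q_i,\ldots,Q_i}_{d-1}]=1
\qquad(1\leq i\leq m).
\]
The largest subgroup that ends such a chain is denoted by
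$\mathfrak X_d(S)$.
\end{defi}

We have $\mathfrak X_3(S)\leq\cdots\leq\mathfrak X_p(S)=\mathfrak X(S)$.
Oliver's conjecture \cite[Conjecture~3.9]{Oliver} is the inclusion
$J_e(S)\leq\mathfrak X(S)$ for odd $p$.

\begin{lem}[{\cite[Section~2]{Lynd}}]\label{lem:PS}
If $X=\mathfrak X_d(S)$ is a proper subgroup of $S$, then
$\Omega_1(Z(X))$ is a PS-module of degree $d$ for $S/X$.
\end{lem}

\begin{proof}[Proof of Corollary~\ref{cor:kF}]
Let $d$ be the least degree of a nonidentity element of
$\Omega_1(Z(G))$. There is nothing to prove if $d=2$, so let $d\geq3$.
The abelian case of Theorem~\ref{thm:main} gives $(d-2)/15\leq k$, which
is the first assertion.

If $k=1$, Lemma~\ref{lem:offender} provides a quadratic offender $E$. For
$H=E$ we have $C_1=V$. Theorem~\ref{thm:series} then gives
$|V:C_V(E)|>|E|$, a contradiction. Hence $d=2$ when $k=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
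Apply Theorem~\ref{thm:main} to the $\ell$ nontrivial terms of the
derived series of $G$, and multiply the resulting inequalities. The
second bound holds because the unitriangular group of degree $n$ has
derived length $\lceil\log_2n\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:oliver}]
We may assume that $X\neq S$. Put $G=S/X$ and $V=\Omega_1(Z(X))$. By
Lemma~\ref{lem:PS}, $V$ is a PS-module of degree $d$ for $G$. Every
abelian section of $G$ is a quotient of $H/H'$ for some $H\leq G$, so (1)
follows from Theorem~\ref{thm:main}.

For (2), let $E=BX/X$, so that $|E|=p^r$. The subgroup $(B\cap X)V$ of
$X$ is elementary abelian, and $B\cap V\leq C_V(E)$. Hence
\[
\operatorname{rk}X\geq\operatorname{rk}B-r+\dim V/C_V(E).
\]
Theorem~\ref{thm:main} gives $\dim V/C_V(E)\geq(d-2)r/15$. By
Corollary~\ref{cor:kF}, $V$ is not an $F$-module, so also
$\dim V/C_V(E)\geq r+1$. This proves (2).

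Taking $d=3$ in (2), we see that every elementary abelian subgroup of
largest rank in $S$ lies in $\mathfrak X_3(S)$. Therefore
$J_e(S)\leq\mathfrak X_3(S)$.
\end{proof}

\end{document}
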